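\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
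\newcommand{\V}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bR}{\mathbf R}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\by}{\mathbf y}
\newcommand{\sq}{\mathsf q}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\newcommand{\near}{\mathrm{near}}
\DeclareMathOperator{\spann}{span}

\begin{document}

\title[Quintic 3-folds from a Fano orbifold]{Higher Genus Gromov--Witten
Invariants of Quintic 3-folds from a Fano Orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Physicists predicted that the Gromov--Witten potentials of a quintic 3-fold
(i) are polynomials in five generators, (ii) satisfy holomorphic anomaly
equations and (iii) are regular at the orbifold point. Guo, Janda and Ruan
established all three, with (i) in a graded form, by means of logarithmic
gauged linear sigma models. We give a short proof that uses only ordinary
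stable maps. The quintic $\mathsf F=0$ is a torus fixed component of the Fano
orbifold $\mathsf F+s_1t_1+\dots+s_Nt_N=0$. The invariants of this orbifold are
polynomial in the Novikov variable, which leads to (i) and (ii), and in the
equivariant parameter, which leads to (iii).
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry describes the Gromov--Witten (GW) potentials $F_g$ of a quintic
3-fold through the periods of its mirror family. Candelas and his collaborators
\cite{CdOGP} predicted $F_0$, and Bershadsky, Cecotti, Ooguri and Vafa
\cite{BCOV} proposed a recursion in the genus. Yamaguchi and Yau \cite{YY} put
this recursion in algebraic form. After normalization, $F_g$ should be a
polynomial in five generators, and holomorphic anomaly equations should
determine its dependence on four of them. The remaining function of one
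variable is constrained at the orbifold and conifold points \cite{HKQ}.

The predicted formulae were proved in genus zero by Givental \cite{Gi96} and
Lian--Liu--Yau \cite{LLY}, in genus one by Zinger \cite{Zi}, and in genus two by
Guo--Janda--Ruan \cite{GJR17}. For arbitrary genus there are two approaches.
Guo--Janda--Ruan \cite{GJR18} use the logarithmic gauged linear sigma model (log
GLSM) \cite{CJR21,CJR22} to obtain graded finite generation, orbifold regularity
and the anomaly equations. Chang--Guo--Li \cite{CGL21,CGL18} use mixed-spin-$P$
(MSP) fields \cite{CGLL} to obtain finite generation, the Feynman rule of
\cite{BCOV} and the anomaly equations. The recent work on the conifold gap
\cite{CGYZ} and on the Landau--Ginzburg/Calabi--Yau correspondence
\cite{GJR26,CCF} rests on the same two theories. In either approach one must
first construct a new moduli space, together with its virtual cycle and its
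localization formula.

Here we prove the theorems of \cite{GJR18} for the quintic without any new
moduli space. Let $X_5=\{\mathsf F(x)=0\}\subset\PP^4$ be a smooth quintic. For
a large prime $N$, consider the weighted projective hypersurface
\begin{equation}\label{eq:W}
 W=\{\mathsf F(x)+s_1t_1+\dots+s_Nt_N=0\},\qquad
 \deg x_i=\deg s_\alpha=1,\quad \deg t_\alpha=4 .
\end{equation}
It is a smooth Fano orbifold. A torus scales $s$ and $t$ with opposite weights,
and its fixed locus consists of $X_5$ and $2N$ isolated points. Localization
relates the GW theories of $W$ and $X_5$ by an $R$-matrix action, which we
invert. Since $W$ is Fano and proper, its invariants are polynomials in the
Novikov variable and the equivariant parameter, and this polynomiality passes to
the quintic. The only invariants of $W$ that we compute are those of rational
curves of degree $\frac14$.

We now fix notation, following \cite{GJR18}. Let $\Omega_{g,n}$ be the
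cohomological field theory (CohFT) of $X_5$, with Novikov variable $Q$, and let
\[
 I(q,z)=\sum_{d\ge0}q^d\,
 \frac{\prod_{k=1}^{5d}(5H+kz)}{\prod_{k=1}^{d}(H+kz)^5}
 =I_0+I_1\frac Hz+\cdots,\qquad H^4=0 .
\]
We identify $Q=qe^{I_1/I_0}$ and put
\[
 D=q\frac d{dq},\quad I_{1,1}=1+D\frac{I_1}{I_0},\quad
 L=(1-5^5q)^{-1/5},\quad Z=L^5,\quad \partial_u=L^{-1}D .
\]
The five generators are $L$ and
\[
 \X_k=\partial_u^k\log\frac{I_0}L\quad(k=1,2,3),\qquad
 \Y=\partial_u\log\frac{I_0I_{1,1}}{L^2};
\]
we also write $\X=\X_1$. The normalized basis of $E=H^{\mathrm{ev}}(X_5)$ is
\[
 \phi_0=1,\qquad \phi_1=\frac{I_{1,1}}LH,\qquad
 \phi_2=\frac{L^3}{I_0^2I_{1,1}}H^2,\qquad \phi_3=\frac{L^2}{I_0^2}H^3 .
\]
For $2g-2+n>0$, set
\[
 \bar\Omega_{g,n}=5^{g-1}(L/I_0)^{2g-2}\,\Omega_{g,n},\qquad
 \bar F_{g,n}=\int_{\M_{g,n}}\bar\Omega_{g,n}(\phi_1^{\otimes n}),\qquad
 \bar F_g=\bar F_{g,0}.
\]
Then $\bar\Omega$ is a CohFT with unit $\phi_0$ and pairing
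$(\phi_i,\phi_j)=\delta_{i+j,3}$.

\subsection{Graded finite generation and orbifold regularity}

\begin{definition}
Let $\bA_k=\spann_\QQ\{L^{-k}Z^b: b\le k\le 5b\}\subset\QQ[L]$. Let
$\bR_k\subset\QQ[\X_1,\X_2,\X_3,\Y,L]$ be the sum of the spaces
$\X_1^{i_1}\X_2^{i_2}\X_3^{i_3}\Y^{j}\bA_l$ with $i_1+2i_2+3i_3+j+l=k$.
\end{definition}

These are the graded pieces of the ring $\bR$ of \cite{GJR18}.

\begin{theorem}[Graded finite generation]\label{thm:fg}
Let $2g-2+n>0$. Then
\begin{enumerate}
\item $\bar\Omega_{g,n}(\phi_{a_1},\dots,\phi_{a_n})\in
H^{2m}(\M_{g,n},\QQ)\otimes\bR_m$, where $m=3g-3+\sum_ia_i$;
\item $\bar F_{g,n}\in\bR_{3g-3+n}$.
\end{enumerate}
\end{theorem}

The proof produces a definite polynomial for each $\bar F_{g,n}$, and the
statements below refer to it. (It is the only such polynomial, since the
generators are algebraically independent \cite{Mo}. We do not use this.)

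\begin{corollary}[Orbifold regularity]\label{cor:orb}
For $g\ge2$, the polynomial $\bar F_g$ contains no negative power of $L$,
and\footnote{In \cite{GJR18} the vanishing of $a_{i,g}$ is printed for
$i\le\lceil(3g-3)/5\rceil$. The inequality should be strict: the genus two
formula given there has $a_{1,2}\neq0$.}
\[
 L^{3g-3}\bar F_g\big|_{\X_1=\X_2=\X_3=\Y=0}
 =\sum_{i=\lceil(3g-3)/5\rceil}^{3g-3}a_{i,g}Z^i,\qquad a_{i,g}\in\QQ .
\]
\end{corollary}

\subsection{Holomorphic anomaly equations}

We may replace $\X_1,\X_2,\X_3,\Y$ by Yamaguchi--Yau's generators
\[
 \U=\X,\qquad \V=\X+\Y,\qquad \V_2=\partial_u\U+\U^2-\U\V,\qquad
 \V_3=(\partial_u+\V)\V_2 .
\]
In these variables, with $L$ held fixed, put
$\partial_0=\partial_\V-\U\partial_{\V_2}-\U^2\partial_{\V_3}$ and
$\partial_1=\partial_\U$.

\begin{theorem}\label{thm:hae}
For $g\ge2$ we have
\[
 -\partial_0\bar F_g=\frac12\bar F_{g-1,2}
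 +\frac12\sum_{\substack{g_1+g_2=g\\ g_1,g_2\ge1}}\bar F_{g_1,1}\bar F_{g_2,1},
 \qquad \partial_1\bar F_g=0 .
\]
\end{theorem}

We quote the following results, each stated where it is used: virtual
localization, the standard genus zero identities and the ancestor--descendant
formula, the group law of the $R$-matrix action, the genus zero mirror theorem
for $X_5$, and the Givental--Teleman theorem. The last is applied only to the
isolated fixed points.

\begin{remark}
Several ideas are borrowed. The plan of placing the quintic in a Fano-like
theory with polynomial correlators, the use of $N\gg0$ weights at roots of
unity, and the passage to a frame with rational correlators come from
Chang--Guo--Li--Li \cite{CGLL,CGL21,CGL18}. Theirs is the closest earlier work.
MSP theory is described in \cite{CGYZ} as a curve count on the singular cone
over $X_5$. Our new step is to replace that cone by the smooth stack $W$, as
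suggested by Kn\"orrer periodicity \cite{Kn}. Fan--Lee \cite{FL} earlier
localized ordinary stable maps to a blow-up with $X_5$ as a fixed component, and
obtained a recursion for the invariants. Proposition~\ref{prop:loc} adapts
arguments of Givental \cite{Gi01a} and Coates--Givental--Tseng \cite{CGT}. An
inverse $R$-matrix action is also used in \cite{CCF}, and the correction in
Lemma~\ref{lem:rat} is a version of Kato's transformation between projections
\cite{Ka}. Anomaly equations are derived by differentiating a graph sum in
\cite{LP,GJR18,CGL18}, and we do the same.
\end{remark}

\begin{remark}
The paper \cite{GJR18} also treats an ``extended quintic family'', obtained by
varying constants in the log GLSM comparison formula, and expresses it as a graph
sum over the formal quintic. That family is defined by log GLSM cycles, and we
make no claim about it. For the quintic itself, the statements above are those
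of \cite{GJR18}.
\end{remark}

\subsection{Plan of the paper}
Section~\ref{sec:W} computes the quantum connection of $W$, and
Section~\ref{sec:structure} compares the theories of $W$ and $X_5$.
Theorem~\ref{thm:fg} and Corollary~\ref{cor:orb} are proved in
Section~\ref{sec:fg}, and Theorem~\ref{thm:hae} in Section~\ref{sec:hae}. A bound
on the pole order at the conifold point, needed in Section~\ref{sec:fg}, is
deferred to Section~\ref{sec:con}.

\section{A Fano orbifold and its quantum connection}\label{sec:W}

\subsection{The target}
Fix a prime $N\ge11$. The hypersurface $W$ of \eqref{eq:W} is a smooth proper
Deligne--Mumford stack of dimension $2N+3$ with $c_1(W)=5NH$. Let
$\TT\subset(\CC^*)^N$ be the subtorus on which the product of the coordinates
is $1$. Its $\alpha$th coordinate scales $s_\alpha$, and scales $t_\alpha$
inversely. We choose the equivariant class $H$ so that $x_i$, $s_\alpha$,
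$t_\alpha$ have classes $H$, $H+\lambda_\alpha$, $4H-\lambda_\alpha$, and we
specialize
\[
 \lambda_\alpha=e^{2\pi\sqrt{-1}\,\alpha/N}\lambda,\qquad \mu:=\lambda^N .
\]
Since $N$ is prime, no nontrivial character of $\TT$ specializes to zero, so
localization remains valid. The fixed locus $W^\TT$ consists of
$X_5=\{s=t=0\}$, of $N$ points, and of $N$ copies of $B\ZZ_4$.

The inertia stack has components $W_0=W$ and
$W_1,W_2,W_3\cong\{x=s=0\}=\PP(4,\dots,4)$. On $W_k$ the line bundle $\cO(1)$ has
age $k/4$, and the tangent bundle has age $k(N+4)/4$. Let $\one_k$ be the unit
of $H^*(W_k)$, and put $W_4=W_0$ and $\one_4=\one_0=\one$. By the Lefschetz
theorem, the even part $V$ of the equivariant Chen--Ruan cohomology is free of
rank $5N+4$ over $\CC[\lambda]$, with basis
\[
 H^j\one_k,\qquad 0\le k\le3,\quad 0\le j\le\dim W_k .
\]
The pairing $\eta$ is integration over the inertia stack. It is perfect over
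$\CC[\lambda]$.

Let $\Omega^W$ be the equivariant CohFT of $W$ \cite{AGV}, with Novikov variable
$\sq$. Curves have degrees in $\frac14\ZZ$. Cohomological degrees are complex,
and $\psi$-classes are those of coarse curves.

\begin{lemma}\label{lem:poly}
For $\gamma_i\in V$ we have $\Omega^W_{g,n}(\gamma_1,\dots,\gamma_n)\in
H^*(\M_{g,n})\otimes\CC[\lambda,\sq^{1/4}]$.
\end{lemma}

\begin{proof}
The coefficient of $\sq^d$ is polynomial in $\lambda$ by properness. It has
degree $(2N+3)(g-1)+\sum\deg\gamma_i-5Nd$, so it vanishes for large $d$.
\end{proof}

\subsection{The quantum connection}
Put $D=\sq\,d/d\sq$, $\theta=H*-zD$ and $\by_k=\sq^{-k/4}\one_k$ for
$0\le k\le3$. As for Fano hypersurfaces of large index \cite{Be}, only curves of
minimal degree contribute to $\theta$.

\begin{proposition}\label{prop:qde}
The operator $H*$ vanishes on odd classes. The vectors $\theta^j\one_k$ span
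$V[\sq^{1/4},z]$ over $\CC[\lambda,\sq^{1/4},z]$, and
\begin{align}
 \big((4\theta-kz)^N-\mu\big)\by_k&=(5\theta-kz)\by_{k-1}\qquad(k=1,2,3),
 \label{eq:sys1}\\
 \theta^4(\theta^N+\mu)\big((4\theta)^N-\mu\big)\by_0&=5\sq\,(5\theta-4z)\by_3 .
 \label{eq:sys2}
\end{align}
In particular $\cP\one=0$, where
\begin{equation}\label{eq:P}
 \cP=\theta^4(\theta^N+\mu)\prod_{j=0}^3\big((4\theta+jz)^N-\mu\big)
 -5\sq\prod_{k=1}^4(5\theta-kz).
\end{equation}
\end{proposition}

\begin{proof}
The Chen--Ruan cohomology is generated over $\CC[\lambda]$ in degrees at most
$2N+3$, and $\deg\sq^{1/2}=5N/2>2N+4$. So only curves of degree $\frac14$
contribute to $H*$. The ages of $\cO(1)$ at two markings of such a curve add up
to $\frac14$ modulo $1$, so the markings lie in $W_k$ and $W_{5-k}$ for some
$1\le k\le4$. We claim that
\begin{equation}\label{eq:lines}
 \langle\gamma,\gamma'\rangle_{0,2,1/4}
 =4\int_{W_k\times W_{5-k}}(\gamma\otimes\gamma')\big((5-k)H_1+kH_2\big).
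\end{equation}
By the dimension formula, the virtual cycle pushes forward to a divisor class on
$W_k\times W_{5-k}$. To compute it we may remove the locus where the two points
coincide in $W$, which has codimension at least two. The domain of the map $f$
is then irreducible. By symmetry it suffices to treat $k=1,2$.

For $k=1$ the domain is $\PP(1,4)$ and $f[a:b]=[ax:as:a^4t+bt']$. The map is
determined by its values $[t']\in\PP^{N-1}$ and $[x:s:t]$ at the markings. It
lands in $W$ exactly when $[x:s:t]\in W$ and $\sum s_\alpha t'_\alpha=0$. This is
a divisor of class $4H_1+H_2$ in $\PP^{N-1}\times W$, and
$\int_{\PP^{N-1}}=4\int_{W_1}$.

For $k=2$ the bundle $f^*\cO(1)$ has degree $\frac14$ and ages
$\frac24,\frac34$, so it has no cohomology. Hence $x=s=0$, and $f$ is the line
through two points of $\PP^{N-1}$, with automorphism group $\ZZ_4$. The
obstruction space is the line $H^0(f^*\cO(5))$. The fourth power of a generator
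is $\ell_1^2\ell_2^3$, where $\ell_i$ is a linear form vanishing at the $i$th
marking. Since $\ell_i$ generates $\cO(4)$ at the other marking, the obstruction
bundle has class $3H_1+2H_2$. Finally,
$\frac14\int_{\PP^{N-1}\times\PP^{N-1}}=4\int_{W_2\times W_3}$. This proves
\eqref{eq:lines}.

By the divisor equation, for $\gamma\in H^*(W_k)$,
\[
 H*\gamma=H\gamma+\sq^{1/4}\Big((5-k)\int_{W_k}H\gamma
 +kH\int_{W_k}\gamma\Big)\one_{k-1}.
\]
Odd classes localize to $H^3(X_5)$, so they are killed by $H*$. Let
$r=\dim W_k$ and $c=\int_{W_k}H^r$. Thus $c=4^{-N}$ for $k\le3$ and
$c=5\cdot4^{-N}$ for $k=4$. Also $\int_{W_k}H^{r+1}=0$, because
$\sum\lambda_\alpha=0$. We get $\theta^j\one_k=H^j\one_k$ for $j<r$, and
\begin{align*}
 \theta^r\one_k&=H^r\one_k+(5-k)c\,\sq^{1/4}\one_{k-1},\\
 \theta^{r+1}\one_k&=H^{r+1}\one_k
 +c\,\sq^{1/4}\big(5\theta-\tfrac{5-k}4z\big)\one_{k-1}.
\end{align*}
The first line gives the spanning statement. The second gives \eqref{eq:sys1}
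and \eqref{eq:sys2}, by the classical relations $(4H)^N=\mu$ on $W_1,W_2,W_3$ and
$H^4(H^N+\mu)((4H)^N-\mu)=0$ on $W$, and the rule
$\theta\sq^a=\sq^a(\theta-az)$. To obtain \eqref{eq:P}, apply
$\prod_{j=1}^3((4\theta+jz)^N-\mu)$ to \eqref{eq:sys2}.
\end{proof}

\section{The structure theorem}\label{sec:structure}

\subsection{The $R$-matrix action}\label{sec:action}
For a series $M(z)$ of linear maps, let $M^\dagger(z)$ be the adjoint of
$M(-z)$. We call $M$ \emph{symplectic} if it is invertible with inverse
$M^\dagger$. Let $\Omega'$ be a CohFT on $(V',\eta',\one')$ and let
$M\colon V[[z]]\to V'[[z]]$ be symplectic. Define $M^\star\Omega'$ as the usual
sum over stable graphs, with the following placements:
\begin{enumerate}
\item at a leg with insertion $\gamma$, the vector $M(\psi)\gamma$;
\item at an edge, the bivector
$\big(\eta'^{-1}-(M(\psi)\otimes M(\psi'))\eta^{-1}\big)/(\psi+\psi')$;
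\item at a vertex $v$, the class
$\sum_k\frac1{k!}\pi_{k*}\Omega'_{g_v,n_v+k}(\,\cdots,T(\psi)^{\otimes k})$,
where $\pi_k$ forgets the last $k$ points and $T(z)=z(\one'-M(z)\one)$.
\end{enumerate}
This is the unit-preserving action of $R=M^{-1}$. By \cite[Section~2]{PPZ},
$M^\star\Omega'$ is a CohFT with unit $\one$, and
$(M_1M_2)^\star=M_2^\star M_1^\star$. There $T=O(z^2)$. We allow $T$ a linear
term that vanishes at $\sq=0$; the sums still converge, and the dimension counts
in the proofs need only $T(0)=0$.

Suppose that on a direct summand of $\Omega'$ the vector $M(0)\one$ is $c$ times
the unit. By the dilaton equation, we may then drop the linear term of $T$ on
that summand, provided we multiply the summand by $c^{-(2g-2+n)}$ and its unit by
$c$. When $M(0)\one=\one'$, the class $(M^\star\Omega')_{g,n}$ is a finite sum
involving only the coefficients of $z^j$ in $M$ with $j\le3g-3+n$.

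\subsection{Localization}
Restriction identifies the localized state space of $W$ with that of $W^\TT$.
Let $\Omega^\sigma$ be the CohFT of $W^\TT$, twisted by the inverse Euler class
of the normal bundle and shifted by a class $\sigma\equiv0\bmod\sq^{1/4}$. Define
$S_\sigma$ by
\[
 (S_\sigma(z)a,b)=(a,b)+\Big\langle\!\!\Big\langle\frac a{z-\psi},b
 \Big\rangle\!\!\Big\rangle_{0,2},
\]
where double brackets sum over all degrees and over any number of insertions of
$\sigma$. Define $S_W$ likewise for $W$, with $\sigma=0$. The coefficients of the
powers of $\sq$ in these series are rational in $z$. \emph{We expand them at
$z=0$}, and write $[\;\cdot\;]_+$ for the part with nonnegative exponents. Note
that $S_\sigma$ is a series in $z^{-1}$, so
$[S_\sigma[f]_+]_+=[S_\sigma f]_+$.

We recall three standard facts \cite{KM,Gi01b,Ts}, valid for both theories.
\begin{itemize}
\item[(S1)] $S$ is symplectic, and
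$\lla\frac a{z-\psi},\frac b{w-\psi}\rra_{0,2}
=\big((S(z)a,S(w)b)-(a,b)\big)/(z+w)$.
\item[(S2)] $S\circ(H-zD)=\big((H+D\sigma)*_\sigma-zD\big)\circ S$.
\item[(S3)] After push-forward to $\M_{g,n}$, a descendant insertion $f(\psi)$
equals the ancestor insertion $[Sf]_+(\psi)$.
\end{itemize}

\begin{proposition}\label{prop:loc}
There is a unique $\sigma$ for which $M=S_\sigma S_W^{-1}$ satisfies
$[z^{-1}]M\one=0$. For this $\sigma$, the series $M$ has no pole at $z=0$, and
$\Omega^W=M^\star\Omega^\sigma$.
\end{proposition}

\begin{proof}
We have $S_\sigma\one=\one+\sigma/z+\cdots$ and $S_W\equiv1\bmod\sq^{1/4}$. So
$\sigma$ is determined order by order in $\sq^{1/4}$, separately on each fixed
component.

\emph{Step 1.} We apply virtual localization \cite{GP,Liu}. A component of a
$\TT$-fixed stable map either maps into $W^\TT$, or is a rational curve with at
most two special points that covers an orbit closure. Call the latter
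\emph{moving}. A \emph{core} is a connected component of the union of the
components of the first kind. At a node between a core and a moving component,
the smoothing parameter has nonzero weight. Such a node therefore persists along
a connected component of the fixed locus. By the normalization sequence, the
localization contribution splits there into the contributions of the two sides,
joined by $\eta^{-1}/(-\psi-\psi')$. A core contributes the twisted virtual cycle
of $W^\TT$. We will not need to evaluate the contribution of anything else.

Consider a genus zero correlator with an insertion $a/(-z-\psi)$. If the marking
is on a core, $\psi$ is nilpotent and only negative powers of $z$ occur. If it is
on a moving component, $\psi$ has nonzero weight and only nonnegative powers
occur. So $[\;\cdot\;]_+$ selects exactly the fixed maps of the second kind.

Let $2g-2+n>0$. Stabilizing the domain of a fixed map contracts all moving
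components. Remove the cores that are not entirely contracted. What remains are
rational trees, attached to these cores along moving components. They are
\emph{tails} (one attaching node), \emph{legs} (one node and one marking) and
\emph{bridges} (two nodes). By the previous paragraph, the string equation and
(S1), the sums over all tails, legs and bridges are
\begin{equation}\label{eq:pieces}
 \epsilon(z)=[z(\one-S_W^{-1}\one)]_+,\qquad [S_W^{-1}\gamma]_+,\qquad
 \Big[\frac{\eta^{-1}-(S_W^{-1}(z)\otimes S_W^{-1}(w))\eta^{-1}}{z+w}\Big]_+ .
\end{equation}
Here $z,w$ stand for the $\psi$-classes on the cores, and the second expression
includes the case that the marking is itself on the core. Thus $\Omega^W$ is a
sum over stable graphs, with legs and edges as in \eqref{eq:pieces}. Its vertices
carry descendant classes of $W^\TT$ with any number of insertions
$\epsilon(\psi)$.

\emph{Step 2.} Write $\epsilon=\sigma+(\epsilon-\sigma)$ and absorb $\sigma$ in
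the shift. Since $\sigma=[z(\one-S_\sigma^{-1}\one)]_+$, (S3) turns
$\epsilon-\sigma$ into
\[
 T=[S_\sigma(\epsilon-\sigma)]_+=[z(\one-M\one)]_+ .
\]
By the choice of $\sigma$ we have $T(0)=0$.

Now localize the two-point function $S_W^{-1}\gamma$, and put
$\ell=[S_W^{-1}\gamma]_+$. Its polar part comes from maps whose first marking is
on a core. That core carries one leg and some tails. Terms with $k\ge1$
insertions of $\epsilon-\sigma$ vanish, because $T(\psi)^{\otimes k}$ has degree
at least $k>\dim\M_{0,k+2}$. Hence, for dual bases $e_a,e^a$,
\[
 S_W^{-1}\gamma=\ell(z)+\sum_ae^a\Big\langle\!\!\Big\langle
 \frac{e_a}{-z-\psi},\ell(\psi)\Big\rangle\!\!\Big\rangle_{0,2}
 =S_\sigma^{-1}[S_\sigma\ell]_+ .
\]
The last equality holds for every series $\ell$: for $\ell=b/(w-z)$ it is (S1).
So $M\gamma=[S_\sigma\ell]_+$ has no pole.

\emph{Step 3.} Apply (S3) at every vertex. The legs become $M\gamma$ and the
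tails become $T=z(\one-M\one)$. The bridges become the nonnegative part of
\[
 \frac{\eta^{-1}-(M(z)\otimes M(w))\eta^{-1}}{z+w}
 +\frac{(S_\sigma(z)\otimes S_\sigma(w))\eta^{-1}-\eta^{-1}}{z+w}.
\]
The first term is a power series, because $M$ is symplectic. The second has
negative total degree and drops out. This is the graph sum
$M^\star\Omega^\sigma$.
\end{proof}

\subsection{The quintic summand}
From now on $q=\sq/\mu^5$. Let $*$ denote the quantum product of $X_5$ at
$Q=qe^\tau$, where $\tau=I_1/I_0$. We use the genus zero mirror theorem
\cite{Gi96,LLY} in the following form (see also \cite{ZZ}). The $S$-operator of
$X_5$ with Novikov variable $q$ and shift $\tau H$ satisfies
\begin{equation}\label{eq:mirror}
 S_{\tau H}\,I(q,-z)=I_0\cdot 1,\qquad\text{and}\qquad
 \int_{X_5}(H*H)\,H=\frac{5L^5}{I_0^2I_{1,1}^3}.
\end{equation}
On $E[[z]]$ define
\[
 \theta=I_{1,1}H*-\,zD-zD\log I_0 ,\qquad\text{and put}\qquad
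 \varpi=-\frac{\mu^2}{5L^2}.
\]
Give $H$ and $z$ degree one. Then $\theta$ raises degrees by one, and an element
of $E((z))$ of degree at least $N$ is divisible by $z^{N-3}$. In particular
$\theta^N\equiv0\bmod z^{N-3}$.

\begin{theorem}[Structure theorem]\label{thm:structure}
Let $\Omega'$, with state space $V'$, be the summand of $\Omega^\sigma$ that
belongs to the isolated fixed points. There is a symplectic map
$M=(\rho,\rho')\colon V[[z]]\to(E\oplus V')[[z]]$ such that
\begin{equation}\label{eq:structure}
 \Omega^W=M^\star\big(\varpi^{g-1}\bar\Omega\oplus\Omega'\big),
\end{equation}
where $E$ has the pairing $\varpi^{-1}\delta_{i+j,3}$. It satisfies
$\rho\theta=\theta\rho$ and
$\rho'\theta=((H+D\sigma)*_\sigma-zD)\rho'$. For $0\le k\le3$,
\begin{equation}\label{eq:rho}
 \rho(\by_k)\equiv(-\mu)^{-k}(5\theta-kz)\cdots(5\theta-z)\phi_0\mod z^{N-3}.
\end{equation}
\end{theorem}

\begin{proof}
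The normal bundle of $X_5$ has Chern roots $H+\lambda_\alpha$ and
$4H-\lambda_\alpha$, and $\prod_\alpha(x\pm\lambda_\alpha)=x^N\pm\mu$. So the
twisting class on $\M_{g,n}(X_5,d)$ is $(-\mu^2)^{g-1}\mu^{-5d}$ plus terms of
degree at least $N$. These terms annihilate the virtual cycle, since both are
pulled back, by forgetting markings, from a space of virtual dimension at most
$3$. Hence the twisted theory of $X_5$ is $(-\mu^2)^{g-1}$ times the untwisted
theory with Novikov variable $q$.

By (S2), the restriction $J$ of $S_W^{-1}\one$ to $X_5$ is killed by $\cP$ with
$\theta=H-zD$. This equation and $J=1+O(\sq^{1/4})$ determine $J$ recursively:
\[
 J=\sum_{d\in\ZZ_{\ge0}}\sq^d\,\frac{\prod_{k=1}^{5d}(5H-kz)}
 {\prod_{k=1}^d(H-kz)^5\big((H-kz)^N+\mu\big)
  \prod_{k=1}^{4d}\big((4H-kz)^N-\mu\big)} .
\]
So $J=I(q,-z)$ up to terms of degree at least $N$. As $S_{\tau H}$ preserves
degrees, \eqref{eq:mirror} gives $S_{\tau H}J\equiv I_0\bmod z^{N-3}$. By
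uniqueness, $\sigma|_{X_5}=\tau H$.

Let $\rho$ be $I_0^{-1}$ times the $E$-component of the map in
Proposition~\ref{prop:loc}, and let $\rho'$ be its $V'$-component. Then
$\rho(\one)\equiv\phi_0$. Removing the linear term $z(1-I_0)$ of $T$ and
rescaling by $I_0$ turns the quintic summand into
$(-\mu^2)^{g-1}I_0^{2-2g}\Omega_{g,n}=\varpi^{g-1}\bar\Omega_{g,n}$. The
intertwining relations follow from (S2), and \eqref{eq:rho} follows from
\eqref{eq:sys1}.

Finally, $H*$ vanishes on odd classes in both theories, so
$S_W=S_\sigma=1$ on them by (S2). Hence no odd class occurs at a leg or an edge.
For this reason we omit odd classes from the notation; all later transformations
act on them as the identity.
\end{proof}

\section{Graded finite generation and orbifold regularity}\label{sec:fg}

\subsection{A rational frame}
Since $\partial_uL=\frac15(Z-1)$, we have
\[
 \bA_j\bA_k\subset\bA_{j+k},\qquad \partial_u\bA_k\subset\bA_{k+1},\qquad
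 L^{5-k}\in\bA_k\quad(1\le k\le4).
\]
Put $\nabla=L^{-1}I_{1,1}H*-\,z\partial_u-z\X$. By \eqref{eq:mirror},
\begin{equation}\label{eq:nabla}
 \nabla\phi_j=\phi_{j+1}-zc_j\phi_j,\qquad
 (c_0,c_1,c_2,c_3)=(\X,\Y,-\Y,-\X),\qquad \phi_4=0 .
\end{equation}
Moreover $\theta L^j=L^j\big(L\nabla-\frac{j+1}5z(Z-1)\big)$ as operators. It
follows by induction that
\begin{equation}\label{eq:Pi}
 (5\theta-kz)\cdots(5\theta-z)=L^k\,\Pi_k,\qquad
 \Pi_k:=(5\nabla-kzL^4)\cdots(5\nabla-zL^4).
\end{equation}

Let $\cE_k=\sum_{i=0}^3z^{k-i}\bA_{k-i}\nabla^i\phi_0$.

\begin{lemma}\label{lem:frame}
We have $\nabla\cE_k\subset\cE_{k+1}$ and $\Pi_k\phi_0\in\cE_k$. There is
$\kappa\in\bA_2$ such that the vectors $b_j=\nabla^j\phi_0$ $(j\le2)$ and
$b_3=\nabla^3\phi_0+\kappa z^2\nabla\phi_0$ are
\begin{equation}\label{eq:b}
\begin{aligned}
 b_0&=\phi_0,\qquad b_1=\phi_1-z\U\phi_0,\qquad
 b_2=\phi_2-z\V\phi_1+z^2(\V_2+\U\V)\phi_0,\\
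 b_3&=\phi_3-z\U\phi_2-z^2\V_2\phi_1-z^3(\V_3-\U\V_2)\phi_0 .
\end{aligned}
\end{equation}
Furthermore $\V_2=\X_2-\X\Y$ and
$\V_3=\X_3+4\X\X_2+\X^3-\X^2\Y+\kappa\X$, so $\V_k\in\bR_k$.
\end{lemma}

\begin{proof}
By \eqref{eq:mirror} and (S2), the Picard--Fuchs equation of $I$ reads
$(5\theta)^4\phi_0=(1-Z^{-1})L^4\Pi_4\phi_0$. Expand
$(5\theta)^4=L^4\Pi_4-\sum_{i\le3}n_iz^{4-i}L^i\Pi_i$, with $n_i\in\ZZ$, using
\eqref{eq:Pi}. The equation becomes
\[
 \Pi_4\phi_0=\sum_{i\le3}n_iz^{4-i}L^{i+1}\Pi_i\phi_0 .
\]
Since $L^{i+1}\in\bA_{4-i}$, this gives
$\nabla^4\phi_0=\sum_{i\le3}z^{4-i}\alpha_{4-i}\nabla^i\phi_0$ with
$\alpha_j\in\bA_j$. The first assertion follows.

From \eqref{eq:nabla} we obtain $b_1$ and $b_2$ as stated. With
$\omega=\partial_u\V+\V^2+\V_2$ we also obtain
\begin{align*}
 \nabla^3\phi_0&=\phi_3-z\U\phi_2+z^2\omega\phi_1-z^3(\V_3+\U\omega)\phi_0,\\
 \nabla^4\phi_0&\equiv z^2(\omega+\V_2)\phi_2\mod\phi_0,\phi_1 .
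\end{align*}
Hence $\alpha_1=0$ and $\omega=-\V_2-\kappa$, where $\kappa=-\alpha_2$. This
gives $b_3$. It also says that $\partial_u\Y=-3\X_2-\X^2-\Y^2-\kappa$, which
gives the formula for $\V_3$.
\end{proof}

Let $E_b$ be the span of the $b_j$, with unit $b_0$ and pairing
$(b_i,b_j)=\delta_{i+j,3}$. Formula \eqref{eq:b} defines an isomorphism
$\Phi\colon E_b[[z]]\to E[[z]]$. One checks directly that $\Phi$ is symplectic,
even if $\U,\V,\V_2,\V_3$ are regarded as indeterminates. Set
\[
 \Omega^B=\Phi^\star\bar\Omega .
\]
Everything will follow from the next statement.

\begin{proposition}\label{prop:key}
Let $2g-2+n>0$ and $m=3g-3+n-\sum_ik_i$. Then
\[
 f:=\int_{\M_{g,n}}\Omega^B_{g,n}(b_{a_1},\dots,b_{a_n})\prod_i\psi_i^{k_i}
 \ \in\ \bA_m .
\]
\end{proposition}

The class $\bar\Omega_{g,n}(\phi_{a_1},\dots,\phi_{a_n})$ has pure degree
$3g-3+\sum a_i$. Since $\Phi$ is homogeneous, the same holds for $\Omega^B$. So
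we may assume that $m=3g-3+\sum a_i\ge0$. We may also assume $n\ge1$, because
$\int\Omega^B_{g,1}(b_0)\psi_1=(2g-2)\int\Omega^B_{g,0}$. We must show that
$L^mf$ is a combination of the $Z^b$ with $m/5\le b\le m$. The lower bound is
Lemma~\ref{lem:rat} below, and the upper bound is Proposition~\ref{prop:con}.

\subsection{Inverting the structure theorem}
Fix $N>3g+n$, so that all graph sums may be computed modulo $z^{N-3}$. Using
$\Phi$, we regard $\rho$ as a map to $E_b[[z]]$. Then \eqref{eq:structure} holds
with $\Omega^B$ in place of $\bar\Omega$. Put
\[
 \Delta=\mu^5-5^5\sq=(\mu/L)^5,\qquad \bK=\CC[\lambda,\sq^{1/4},\Delta^{-1}],
 \qquad \beta_j=(L/\mu)^jb_j .
\]
In the basis $\beta_j$, the theory $\varpi^{g-1}\Omega^B$ has pairing
$-5\Delta^{-1}\delta_{i+j,3}$, which is perfect over $\bK$. Its correlators are
\begin{equation}\label{eq:corr}
 \langle\beta_{a_1}\psi^{k_1},\dots,\beta_{a_n}\psi^{k_n}\rangle_{g,n}
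 =(-\Delta/5)^{g-1}(L/\mu)^mf .
\end{equation}
The space $(L/\mu)^k\bA_k$ is spanned by the $\mu^{5b-k}\Delta^{-b}$ with
$b\le k\le5b$. So it lies in $\bK$, and its elements have poles of order at most
$k$ along $\Delta=0$. By Lemma~\ref{lem:frame} and the formula for $\theta L^j$,
\begin{equation}\label{eq:thetabeta}
 \theta\beta_j=\mu\beta_{j+1}+\sum_{i\le j}z^{j+1-i}h_{ij}\beta_i,\qquad
 h_{ij}\in\Delta^{-(j+1-i)}\CC[\lambda,\sq],\qquad\beta_4=0 .
\end{equation}

\begin{lemma}\label{lem:rat}
Modulo $z^{N-3}$, the matrix of $\rho$ in the bases $H^j\one_k$ and $\beta_j$ has
entries in $\bK[z]$. The correlators \eqref{eq:corr} lie in $\bK$, and
$L^mf\in Z^{\lceil m/5\rceil}\QQ[Z]$.
\end{lemma}

\begin{proof}
By \eqref{eq:rho} and \eqref{eq:Pi}, $\rho(\by_k)$ is congruent to an element of
$(L/\mu)^k\cE_k\subset\sum_i\bK[z]\beta_i$. The latter module is stable under
$\theta$ by \eqref{eq:thetabeta}. The first claim now follows from
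Proposition~\ref{prop:qde}. It also holds for $\rho^\dagger$, since both pairings
are perfect over $\bK$.

As $M$ is symplectic, $\rho\rho^\dagger=1$ and $\rho'\rho^\dagger=0$. So
$P=\rho^\dagger\rho$ is a projection. Put $\rho_0=\rho(0)$, $P_0=P(0)$ and
\[
 C=\rho^\dagger\rho_0+(1-P)(1-P_0),\qquad G=C\,(C^\dagger C)^{-1/2}.
\]
Then $C(0)=1$, so the square root is defined by the binomial series. Hence $G$ is
symplectic, $G(0)=1$, and $G$ has entries in $\bK[z]$ modulo $z^{N-3}$. We have
$\rho C=\rho_0$ and $\rho'C=\rho'(1-P_0)$. Therefore
$C^\dagger C=(MC)^\dagger MC$ commutes with $P_0$ and is the identity on its
image. It follows that
\[
 \rho G=\rho_0,\qquad \rho'GP_0=0 .
\]
In other words, $MG$ is block diagonal and its first block is the constant
isometry $\rho_0$.

Now evaluate $G^\star\Omega^W=(MG)^\star(\varpi^{g-1}\Omega^B\oplus\Omega')$ on
the vectors $\rho_0^\dagger\beta_{a_i}$. On the right, the legs carry
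$\beta_{a_i}$, while the edges and $T$ have no component in $E_b$. Since $n\ge1$,
only the trivial graph survives, and
\[
 \varpi^{g-1}\Omega^B_{g,n}(\beta_{a_1},\dots,\beta_{a_n})
 =(G^\star\Omega^W)_{g,n}(\rho_0^\dagger\beta_{a_1},\dots,
 \rho_0^\dagger\beta_{a_n}).
\]
The right side has coefficients in $\bK$ by Lemma~\ref{lem:poly}. So
$\mu^{-m}L^mf\in\bK$ by \eqref{eq:corr}.

Since $L^mf\in\QQ[[q]]$, setting $\lambda=1$ shows that
$L^mf=p(q)/(1-5^5q)^e$ for some $p\in\QQ[q]$ and $e\ge0$. Then
$\mu^{-m}L^mf=\mu^{5e-m}p(\sq/\mu^5)\Delta^{-e}$. This has no pole at
$\lambda=0$, so $e-\deg p\ge m/5$. That is the last claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fg} and Corollary~\ref{cor:orb}}
\label{sec:proof}
We have $\bar\Omega=(\Phi^{-1})^\star\Omega^B$, with $T=0$. By \eqref{eq:b}, the
coefficient of $z^k$ in $\Phi^{-1}=\Phi^\dagger$ has entries in $\bR_k$. So in the
graph sum for $\bar F_{g,n}$, a leg carrying $\psi^k$ contributes an element of
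$\bR_k$, and an edge carrying $\psi^k\psi'^l$ contributes an element of
$\bR_{k+l+1}$. By Proposition~\ref{prop:key}, a vertex $v$ whose flags carry
$\psi$-classes of total degree $k$ contributes an element of
$\bA_{3g_v-3+n_v-k}$. The degrees add up to
\[
 \sum_v(3g_v-3+n_v)+\#\{\text{edges}\}=3g-3+n .
\]
This proves part (2) and defines the polynomial $\bar F_{g,n}$.
Corollary~\ref{cor:orb} is then immediate from the definition of $\bR_{3g-3}$.

For part (1), if all $a_i\ge1$, the class is $\bar F_{g,n}$ times the class of a
point when all $a_i=1$, and is zero otherwise. If some $a_i=0$, the class is
pulled back from $\M_{g,n-1}$ and we use induction on $n$. The exceptions are
$\bar\Omega_{0,3}(\phi_0,\phi_a,\phi_b)=\delta_{a+b,3}$ and
$\bar\Omega_{1,1}(\phi_0)=-200$, which lie in $\bR_0$. \qed

\begin{example}
The graph sum for $\int\Omega^B_{1,1}(b_1)$ equals
$\bar F_{1,1}+\frac{200}{24}\U+\frac12(\V+2\U)$. It lies in $\bA_1=\QQ L^4$, and
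its value at $q=0$ is $-\frac1{24}\int c_2(X_5)H=-\frac{25}{12}$. We recover
Zinger's theorem \cite{Zi}:
\[
 \bar F_{1,1}=-\tfrac{59}6\X-\tfrac12\Y-\tfrac{25}{12}L^4 .
\]
\end{example}

\section{Holomorphic anomaly equations}\label{sec:hae}

\subsection{Derivations acting on $\Phi$}
Regard $\U,\V,\V_2,\V_3$ as indeterminates in \eqref{eq:b}, and let
$\widetilde\Omega=(\Phi^{-1})^\star\Omega^B$ be the resulting CohFT. It has unit
$\phi_0$, it has the same pure degrees as $\bar\Omega$, and its integrals are the
polynomials of Section~\ref{sec:proof}. Differentiating \eqref{eq:b} gives
$\partial_i\Phi=\Lambda_i\Phi$ for $i=0,1$. Here
\[
 \Lambda_0\phi_2=-z\phi_1,\qquad \Lambda_1\phi_1=-z\phi_0,\qquad
 \Lambda_1\phi_3=-z\phi_2,
\]
and $\Lambda_0,\Lambda_1$ kill the other basis vectors.

\subsection{Proof of Theorem~\ref{thm:hae}}
The theory $\Omega^B$ does not depend on the indeterminates. So, for
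$\varepsilon^2=0$, the group law gives
\[
 \widetilde\Omega+\varepsilon\,\partial_i\widetilde\Omega
 =(1-\varepsilon\Lambda_i)^\star\,\widetilde\Omega .
\]
On the right $T=0$, and an edge carries $-\varepsilon\Theta_i$, where
\[
 \Theta_0=\phi_1\otimes\phi_1,\qquad
 \Theta_1=\phi_0\otimes\phi_2+\phi_2\otimes\phi_0 .
\]
Take $n=0$. The coefficient of $\varepsilon$ comes from graphs with one edge, so
\[
 -\partial_i\bar F_g=\frac12\int\widetilde\Omega_{g-1,2}(\Theta_i)
 +\frac12\sum_{g_1+g_2=g}\int
 (\widetilde\Omega_{g_1,1}\otimes\widetilde\Omega_{g_2,1})(\Theta_i).
\]
For $i=0$ this is the first equation. For $i=1$ the right side vanishes: the
class $\widetilde\Omega_{g-1,2}(\phi_0,\phi_2)$ is a pull-back from $\M_{g-1,1}$,
and $\widetilde\Omega_{h,1}(\phi_0)$ is not of top degree. \qed

\section{A technical result at the conifold point}\label{sec:con}

In this section $\lambda=1$, so that $\sq=q$ and $\Delta=1-5^5q=Z^{-1}$. By
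\eqref{eq:corr}, the following statement completes the proof of
Proposition~\ref{prop:key}.

\begin{proposition}\label{prop:con}
The correlator \eqref{eq:corr} is $O(\Delta^{g-1-m})$ as $\Delta\to0$.
\end{proposition}

We count poles in the graph sum \eqref{eq:structure}. The count loses a factor
$\Delta^{-c/N}$ with $c$ independent of $N$. This is harmless, because the
correlator is a rational function that does not depend on $N$.

\subsection{The isolated fixed points}
The twisted theory of the isolated fixed points is semisimple: the algebra of
each $B\ZZ_4$ is $\CC[x]/(x^4-c)$ with $c\ne0$. The Givental--Teleman theorem
\cite{Gi01a,Te} says that its shift $\Omega'$ is $(R^{-1})^\star$ of a topological
field theory. Here $R=1+O(z)$ is symplectic, and $R^{-1}$ takes the quantum
connection to the diagonal connection $du_i-z\,d$ in the basis of normalized
idempotents, where the $u_i$ are canonical coordinates. Absorb $R^{-1}$ in $M$,
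and remove the linear term of $T$ as in Section~\ref{sec:action}. We obtain
\begin{equation}\label{eq:full}
 \Omega^W=M^\star\Big(\varpi^{g-1}\Omega^B\oplus\bigoplus_\xi\omega^\xi\Big),
 \qquad M(0)\one=b_0+\sum_\xi e_\xi .
\end{equation}
Each $\omega^\xi$ has rank one, with unit $e_\xi$ and
$\omega^\xi_{g,n}(e_\xi,\dots,e_\xi)=\nu_\xi^{1-g}$, where
$\nu_\xi=(e_\xi,e_\xi)$. The index $\xi$ is the corresponding eigenvalue of $H*$.
The $e_\xi$-component $M_\xi$ of $M$ satisfies
\[
 M_\xi\theta=\theta_\xi M_\xi,\qquad
 \theta_\xi=\xi-zD-\tfrac z2D\log\nu_\xi .
\]

Setting $z=0$ in \eqref{eq:P} shows that $\chi(H)=0$ in the quantum ring, where
\[
 \chi(H)=H^4\big(p(H^N)-5^5q\big),\qquad p(y)=(y+1)(4^Ny-1)^4 .
\]
Invert $q$. Then $(4H)^N-1$ is invertible modulo $\chi$, so $H$ generates the
quantum ring by \eqref{eq:sys1}. As $\deg\chi=5N+4$, that ring is
$\CC[q^{\pm1/4}][H]/(\chi)$. This has three consequences.
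\begin{enumerate}
\item The vectors $\theta^j\one$ span $V[[z]]$ over $\CC[q^{\pm1/4}][[z]]$.
\item The $\xi$ are the $5N$ roots of $p(\xi^N)=5^5q$, and $M_\xi(0)$ is
evaluation at $H=\xi$.
\item The pairing differs from the residue pairing by a unit of the ring. So, for
some unit $\mathsf g$,
\begin{equation}\label{eq:bez}
 \eta^{-1}=\mathsf g(H_1)\,\frac{\chi(H_1)-\chi(H_2)}{H_1-H_2},\qquad
 \nu_\xi^{-1}=\mathsf g(\xi)\chi'(\xi).
\end{equation}
\end{enumerate}

The critical values of $p$ are $0$ and a number greater than $1$, and $p(0)=1$.
So the roots $\xi$ are distinct and nonzero for $0<5^5q<1$, and we continue them
along this interval. At $\Delta=0$, one of the five values of $\xi^N$ has a simple
zero. We call the corresponding $N$ roots \emph{near}. The other $4N$ roots are
\emph{far}; they remain simple and nonzero.

Write $r_\xi=M_\xi\one=1+\sum_{k\ge1}r_kz^k$, and expand the operator $\cP$, with
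$\theta_\xi$ in place of $\theta$, as $\sum_jz^j\mathcal D_j$. It annihilates
$r_\xi$. We have $\mathcal D_0=\chi(\xi)=0$, and $\mathcal D_1=-\chi'(\xi)D$
because $\mathcal D_1$ kills $r_0=1$. Thus
\begin{equation}\label{eq:rec}
 \chi'(\xi)\,Dr_k=\sum_{j\ge2}\mathcal D_jr_{k+1-j}.
\end{equation}
So each $r_k$ is obtained from the preceding ones by a quadrature. Hence it
converges near $q=0$ and continues analytically along the interval. By (1), the
same holds for $M_\xi$. The other ingredients of \eqref{eq:full} are algebraic,
by Lemmas~\ref{lem:poly} and~\ref{lem:rat}. Therefore \eqref{eq:full} remains
valid near $\Delta=0$. For far $\xi$, both $M_\xi$ and $\nu_\xi^{\pm1}$ are
holomorphic at $\Delta=0$.

\subsection{Estimates}
Put $\delta=\Delta^{1/N}$. Let $\cB$ be the ring of functions that are
holomorphic and bounded on some sector $|\arg\Delta|<\varepsilon$,
$0<|\Delta|<\varepsilon$. By Cauchy's estimate, $\Delta D$ preserves $\cB$. Let
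$\cL$ be the $\cB[[z/\delta^{N+1}]]$-span of the $\delta^{-j}\beta_j$ and of the
$e_\xi$ with $\xi$ near. Let $M^{\near}$ consist of $\rho$ and the near
components of $M$. Statements about $\rho$ are understood modulo $z^{N-3}$.

\begin{lemma}\label{lem:est}
For near $\xi$ we have $\nu_\xi^{-1}\in\delta^{N+3}\cB^\times$. Moreover
$\theta\cL\subset\delta\cL$, and
\[
 M^{\near}V\subset\cL,\qquad
 \big(M^{\near}(z)\otimes M^{\near}(w)\big)\eta^{-1}\in\Delta\,\cL\otimes\cL .
\]
\end{lemma}

\begin{proof}
For near $\xi$, the functions $\xi/\delta$ and $\chi'(\xi)/\delta^{N+3}$ are
holomorphic and nonzero at $\delta=0$. The first claim follows from
\eqref{eq:bez}. Since $zD=\delta\cdot(z/\delta^{N+1})\cdot\Delta D$, we get
\[
 \theta_\xi\in\delta\,\cB[z/\delta^{N+1},\Delta D].
\]
Together with \eqref{eq:thetabeta}, this gives $\theta\cL\subset\delta\cL$.

Give $\theta$, $\Delta$, $z$ the weights $1$, $N$, $N+1$. Every monomial of $\cP$
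has weight at least $N+4$. Indeed, those without $z$ form
$\theta^4(p(\theta^N)-1+\Delta)$, and the others have degree at least $4$ in
$\theta$ and $z$. Hence $\mathcal D_j\in\delta^{N+4-(N+1)j}\cB[\Delta D]$. By
\eqref{eq:rec} and induction, $\Delta Dr_k\in\delta^{-(N+1)k}\cB$. Integrating,
we find $r_k\in\delta^{-(N+1)k}\cB$. As $\rho(\one)\equiv\beta_0$, this shows that
$M^{\near}\one\in\cL$. So $M^{\near}\theta^i\one\in\delta^i\cL$, and
$M^{\near}V\subset\cL$ by (1).

The quantum power $H^i$ is congruent to $\theta^i\one$ modulo $z$. So
$M^{\near}H^i\in\delta^i\cL+z\cL\subset\delta^{\min(i,N)}\cL$. Since
$\chi\in(\Delta,H^{N+4})$, formula \eqref{eq:bez} writes $\eta^{-1}$ as a
combination of terms $H^i\otimes H^j$ whose coefficients are holomorphic, and are
divisible by $\Delta$ when $i+j<N$. The last claim follows.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:con}}
We use induction on $2g-2+n$, and then on $m$. Write $h\preceq\Delta^a$ if
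$h\in\delta^{Na-c}\cB$ for some $c$ that depends only on $(g,n)$. The graph sum
\eqref{eq:full} involves $z^k$ only for $k\le3g-3+n$. For such $k$, the
coefficient of $z^k$ in an element of $\cL$ is $\preceq\Delta^{-k}$, in the basis
$\beta_j,e_\xi$.

Let $\mathcal K=\prod_y(1-y^{-1}\theta^N)^N$, where $y$ runs over the four far
values of $\xi^N$, in any order. This operator has holomorphic coefficients at
$\Delta=0$. It preserves $\cL$, it is $\equiv1$ on $E_b[[z]]$, and it is divisible
by $z^N$ on each far component. Insert the vectors
$z^{k_i}\mathcal K\theta^{a_i}\one$, with $z=\psi_i$, into \eqref{eq:full} and
integrate over $\M_{g,n}$.

The left side is bounded by Lemma~\ref{lem:poly}. So it is
$O(\Delta^{g-1-m})$, because $m\ge\max(0,3g-3)\ge g-1$. On the right, the trivial
graph with vertex $\Omega^B$ contributes the correlator with insertions
$\psi^{k_i}\theta^{a_i}\beta_0$. By \eqref{eq:thetabeta},
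$\theta^a\beta_0=\beta_a+\sum_{j\ge1}z^jO(\Delta^{-j})\beta_{a-j}$. By induction
on $m$, this contribution therefore equals \eqref{eq:corr} up to
$O(\Delta^{g-1-m})$.

Consider any other term. Call a vertex near if it carries $\Omega^B$ or a near
$\omega^\xi$, and far otherwise. For a flag $\mathsf h$ at a near vertex, let
$k(\mathsf h)$ be the exponent of its $\psi$-class in this term. At a far vertex
put $k(\mathsf h)=0$.

\emph{Legs.} The $i$th leg $\mathsf h$ must be at a near vertex, by the choice of
$\mathcal K$. Its vector lies in $z^{k_i}\cL$, so it contributes
$\preceq\Delta^{k_i-k(\mathsf h)}$.

\emph{Edges.} Write $(M(z)\otimes M(w))\eta^{-1}=\sum n_{ij}z^iw^j$. The
coefficient of $z^kw^l$ in the edge bivector is
$-\sum_{j=0}^k(-1)^jn_{k-j,\,l+1+j}$. By Lemma~\ref{lem:est}, we have
$n_{ij}\preceq\Delta^{1-i-j}$ if both ends are near, and
$n_{ij}\preceq\Delta^{-i}$ if only the first end is near. If both ends are far,
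$n_{ij}$ is bounded. In every case an edge $(\mathsf h,\mathsf h')$ contributes
$\preceq\Delta^{-k(\mathsf h)-k(\mathsf h')}$.

\emph{Vertices.} Let $k(v)$ be the sum of $k(\mathsf h)$ over the flags at $v$. We
claim that $v$ contributes $\preceq\Delta^{k(v)-(2g_v-2+n_v)}$. A far vertex is
bounded, so this holds. At a vertex with $\Omega^B$ we have $T\equiv0$, and the
claim is the induction hypothesis. At a near $\omega^\xi$ we have
$T=z(1-r_\xi)e_\xi$. For dimension reasons the vertex is a combination of terms
\[
 \nu_\xi^{1-g_v}\prod_ir_{j_i},\qquad \sum_ij_i=3g_v-3+n_v-k(v).
\]
Since $\nu_\xi^{1-g_v}\preceq\Delta^{g_v-1}$ and $r_j\preceq\Delta^{-j}$, the
claim follows.

In the product of these estimates the $k(\mathsf h)$ cancel. The result is
\[
 \preceq\Delta^{\sum_ik_i-(2g-2+n)}=\Delta^{g-1-m}.
\]
Hence \eqref{eq:corr} is $O(\Delta^{g-1-m-c/N})$, with $c$ depending only on
$(g,n)$. It is a rational function of $\Delta$ that is independent of $N$. Taking
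$N>c$ finishes the proof. \qed

\end{document}
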